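\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,stmaryrd,esint}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\seq}[1]{\llbracket #1\rrbracket}
\newcommand{\ep}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
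\newcommand{\bU}{\mathbf U}
\newcommand{\un}{\underline}

\title[Rough solutions of free-surface ideal MHD]{On rough solutions to the free-surface incompressible ideal magnetohydrodynamic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the free-surface incompressible ideal magnetohydrodynamic equations in a bounded domain of $\R^d$ under the Taylor sign condition. We prove local well-posedness in the sense of Hadamard for every $s>\frac d2+1$, assuming only that the velocity, the magnetic field and the surface are of class $H^s$. If the initial magnetic field has no zeros, we prove the same for $s>\frac d2+\frac34$, so that the fields need not be Lipschitz. For such fields in two dimensions, the solution map extends continuously to the whole subcritical range $s>\frac32$.
\end{abstract}

\maketitle

\section{Introduction}

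\subsection{Eulerian formulation}

This paper concerns solutions of low regularity to the incompressible ideal magnetohydrodynamic equations (MHD)
\begin{equation}\label{mhd}
\begin{cases}
\pa_tv+v\cdot\nabla v+\nabla P=B\cdot\nabla B&\text{in }\Omega(t),\\
\pa_tB+v\cdot\nabla B=B\cdot\nabla v&\text{in }\Omega(t),\\
\Div v=\Div B=0&\text{in }\Omega(t).
\end{cases}
\end{equation}
The unknowns are the velocity $v$, the magnetic field $B$, the total pressure $P$, and the bounded connected domain $\Omega(t)\subset\R^d$, $d\ge2$. Let $n$ be the outer unit normal of $\Gamma(t)=\pa\Omega(t)$ and $V_\Gamma$ its normal speed. The boundary conditions are
\begin{equation}\label{bc}
V_\Gamma=v\cdot n,\qquad P=0,\qquad B\cdot n=0\qquad\text{on }\Gamma(t).
\end{equation}
They describe a perfectly conducting plasma surrounded by a vacuum that carries no field. The triple $(v,B,\Gamma)$ is prescribed at $t=0$, and we assume the Taylor sign condition
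\begin{equation}\label{taylor}
-\nabla P\cdot n>0\quad\text{on }\Gamma .
\end{equation}

\subsection{Els\"asser reformulation}

Put $z^\pm=v\pm B$, $D^\pm=\pa_t+z^\pm\cdot\nabla$ and $D_t=\frac12(D^++D^-)$. By \eqref{bc}, both $D^+$ and $D^-$ are tangent to the moving surface. The system \eqref{mhd} becomes
\begin{equation}\label{els}
D^\mp z^\pm+\nabla P=0,\qquad\Div z^\pm=0,
\end{equation}
and the pressure is determined at each time by
\begin{equation}\label{peq}
\Delta P=-\pa_iz^+_l\,\pa_lz^-_i\quad\text{in }\Omega,\qquad P=0\quad\text{on }\Gamma.
\end{equation}
Every quadratic term pairs $z^+$ with $z^-$. These two Alfv\'en waves cross each other with relative velocity $2B$.

\subsection{Previous works}

For $B=0$ one obtains the free-surface Euler equations. Their local theory is due to Wu \cite{Wu}, Lindblad \cite{Lin}, Coutand and Shkoller \cite{CS} and many others. It was brought down to $H^s$, $s>\frac d2+1$, by Alazard, Burq and Zuily \cite{ABZ} for irrotational flows and by Ifrim, Pineau, Tataru and Taylor \cite{IPTTe} in general. At $s=\frac d2+1$ the Euler equations are ill-posed even without a boundary, by Bourgain and Li \cite{BL}.

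For MHD, a priori estimates were obtained by Hao and Luo \cite{HL} and, at lower regularity, by Luo and Zhang \cite{LZ}. Gu and Wang \cite{GW} proved existence and uniqueness for \eqref{mhd}--\eqref{taylor} with $H^4$ data and initial domain $\mathbb T^2\times(0,1)$. Other geometries and the plasma-vacuum problem were treated at high regularity in \cite{SWZ,LX,Zhao}. Two results represent the present state of the theory. Ifrim, Pineau, Tataru and Taylor \cite{IPTT} proved Hadamard well-posedness for $s>\frac d2+1$ under the additional assumption
\begin{equation}\label{wave}
B\cdot\nabla v,\ B\cdot\nabla B\in H^{s-1/2}(\Omega).
\end{equation}
Hao and Yang \cite{HY} recently removed \eqref{wave} when $d=3$, $\frac52<s<4$ and $\overline\Omega$ is diffeomorphic to a ball.

In the whole space, the transversality of Alfv\'en waves gives small global solutions \cite{BSS,HXY,CL}. Zhang \cite{Zh} and Giardi \cite{Gi} showed that it also gives local existence and uniqueness for $s>\frac{d+1}2$, provided that the initial magnetic field is a nonzero \emph{constant}. We know of no earlier well-posedness result for \eqref{mhd}--\eqref{bc} with a nontrivial magnetic field and $s\le\frac d2+1$.

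\section{Main results}

\subsection{Statement of the result}

Let $s>\frac{d+1}2$. A \emph{state of class $H^s$} is a triple $\bU=(v,B,\Gamma)$ with the following properties: $\Gamma$ bounds a bounded connected domain $\Omega$ which is locally the region above the graph of an $H^s$ function; $v,B\in H^s(\Omega)$ are divergence free; and $B\cdot n=0$ on $\Gamma$. The solution of \eqref{peq} then lies in $C^1(\overline\Omega)$. We denote by $\cX^s$ the set of such states that satisfy \eqref{taylor}. A sequence converges in $\cX^s$ if the local graph functions converge in $H^s$ and suitable extensions of the fields converge in $H^s(\R^d)$. A \emph{solution} is a path in $C([0,T];\cX^s)$ that satisfies \eqref{bc} and, in the sense of distributions, \eqref{mhd}, with $P$ given by \eqref{peq}.

\begin{theorem}\label{main}
Let $d\ge2$ and $\bU_0=(v_0,B_0,\Gamma_0)\in\cX^s$. Assume one of the following:
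\begin{enumerate}
\item[(a)] $s>\frac d2+1$;
\item[(b)] $s>\frac d2+\frac34$, and $B_0$ has no zero in $\overline\Omega_0$;
\item[(c)] $d=2$, $s>\frac32$, and $B_0$ has no zero in $\overline\Omega_0$.
\end{enumerate}
Then there are $T_0>0$, a neighborhood $\mathcal V$ of $\bU_0$ in $\cX^s$, and a continuous map $\mathcal V\to C([0,T_0];\cX^s)$ that assigns to each initial state a solution of \eqref{mhd}--\eqref{bc}. The $H^s$ norms of these solutions are uniformly bounded. The $C^\infty$ states are dense in $\mathcal V$ and are mapped to their classical solutions.

In cases \textup{(a)} and \textup{(b)}, the solution is unique in $C([0,T_0];\cX^s)$.
\end{theorem}

Case (a) removes \eqref{wave} for all $d$, all $s>\frac d2+1$ and all domains. In three dimensions, case (b) requires $s>\frac94$, compared with $s=4$ in \cite{GW} and $s>\frac52$ in \cite{IPTT,HY}. The initial magnetic field is as rough as the velocity, and no smallness is assumed.

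\begin{remark}
The hypothesis on $B_0$ is natural for toroidal plasmas. In a solid torus of revolution, or in an annulus, take $v_0=\nabla(x_1^2-x_2^2)$ and let $B_0$ be a small multiple of the rotation field. Then \eqref{taylor} holds by Hopf's lemma, and Theorem \ref{main} applies to all nearby $H^s$ states.
\end{remark}

\begin{remark}
The scaling exponent of the problem is $\frac{d+1}2$ (see \cite{IPTT}), so case (c) covers all subcritical exponents. Two questions are left open. For $d\ge3$ we do not treat $\frac{d+1}2<s\le\frac d2+\frac34$. For $d=2$ and $s\le\frac74$ we prove uniqueness only among limits of classical solutions.
\end{remark}

Apart from classical elliptic and harmonic analysis, the proof uses one external result, and only at high regularity.

\begin{theorem}[{\cite[Theorem 1.9]{IPTT}}]\label{smooth}
Let $s>\frac d2+1$. Every state in $\cX^s$ that satisfies \eqref{wave} generates a unique solution which is continuous in time in this class. For initial surfaces in a fixed $C^{1,\gamma}$ collar of a smooth hypersurface, the time of existence depends only on the $H^s$ norm of the state, the norms in \eqref{wave}, and the lower bound in \eqref{taylor}.
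\end{theorem}

\subsection{Strategy of the proof}

Below $\frac d2+1$ the gradients $\nabla z^\pm$ are unbounded. Our substitute for the Lipschitz bound is
\begin{equation}\label{idea}
|\nabla z^\pm|^2\ls W^\pm,
\end{equation}
where $W^\pm$ is, locally, an integrable function of a \emph{single} scalar phase that is constant along $D^\mp$. We deduce \eqref{idea} from the fixed-time bounds $z^\pm\in H^s$ and $D^\mp z^\pm\in H^{s-1/2}$, and this requires $s>\frac d2+\frac34$. Under the same condition the tangency of $B$ forces $\Gamma\in C^{3/2}$, a quarter of a derivative better than the Sobolev embedding.

Since $B\ne0$, there is a bounded function $\Theta$ with $D^\pm\Theta\ge cW^\pm-C$. An energy estimate with the weight $e^{-\Theta}$ then controls the space-time integral of $W^\mp$ against the top order energy density of $z^\pm$. This is what the quadratic terms require. The device is Alinhac's ghost weight \cite{Al}, which was applied to Alfv\'en waves by Cai and Lei \cite{CL}; phases adapted to the solution appear in \cite{HXY}. In those works the weights measure decay. Here the weight is built from the frequency components of the solution and measures concentration. It is only H\"older continuous, and its commutator with the pressure is absorbed by the flux of the surface energy.

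For the high order estimates we treat the vorticity and the surface separately, as in \cite{SWZ,Zhao}, and symmetrize the surface equation in the manner of \cite{ABZ}. We never estimate high derivatives of $D^\pm P$, and so we do not need \eqref{wave}. As in \cite{IPTT}, two solutions are compared on the intersection of their domains. In case (b) the weights exist for every $H^s$ solution, which makes the uniqueness unconditional.

\section{Preliminary}

\subsection{Notation}

Let $s_*$ be the lower bound for $s$ in the case under consideration. Fix $0<\ep<\frac1{20}$ with $s_0:=s_*+2\ep<s$, an integer $k>s+2d+10$, and $K=k+5$. States and solutions of class $H^k$ are called \emph{smooth}. Constants that depend only on $d$ and these parameters are called \emph{absolute}. We write $x=(x',x_d)$, and $\curl X=(\pa_iX_l-\pa_lX_i)_{i,l}$.

The frequencies $\la,\mu,\nu$ range over $1,2,4,\dots$. The following notation is used on $\R^d$ and, in the same way, on $\R^{d-1}$. Let $S_\la$ be the usual smooth projection to $|\xi|\ls\la$, with $S_{1/2}=0$ and $\Delta_\la=S_\la-S_{\la/2}$. Put
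\[
A_\la f=\la^d(1+\la|\cdot|)^{-d-5}*|f|,\qquad[f]_\beta=\sup_\nu\nu^{-\beta}\|S_\nu f\|_{L^\infty}\quad(\beta\ge0).
\]
By $\Psi_\la$ we denote convolution with $\la^d\psi(\la\cdot)$, where $\psi$ is a Schwartz function whose moments of order less than $K$ vanish. For $\la=1$ any Schwartz kernel is allowed.

As in \cite{KT}, we measure regularity by sequences. A sequence $m=(m_\la)$ is \emph{admissible} if $m_1=1$ and $2^{s_0}\le m_{2\la}/m_\la\le2^{k+1}$. We write $m+\theta$ for $(m_\la\la^\theta)$, and identify a number $s$ with $(\la^s)$. An \emph{order} is a sequence $\sigma=m+\theta$ with $-\frac32\le\theta\le1$. It grows geometrically, since $s_0>\frac32$. No constant below depends on $m$.

A \emph{weight} is a family of functions $w=(w_\la)$ such that, with an absolute constant $C_0$,
\begin{equation}\label{w}
1\le w_\mu(y)\le C_0\big(1+\mu/\la+\mu|x-y|\big)w_\la(x)\qquad\text{for all }x,y,\la,\mu.
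\end{equation}
The pullback of a weight by a map with absolute Lipschitz constant is a weight, which we denote by the same letter. By Schur's test,
\begin{equation}\label{A}
\|w_\la^{1/2}A_\nu f\|_{L^2}\ls(1+\la/\mu+\la/\nu)^{1/2}\|w_\mu^{1/2}f\|_{L^2}.
\end{equation}
For a family of functions $(G_\la)$ and a function $f$ we set
\[
\seq{G_\la}_{\sigma,w}^2=\sum_\la\sigma_\la^2\int w_\la|G_\la|^2,\qquad\|f\|_{\sigma,w}=\seq{\Delta_\la f}_{\sigma,w},
\]
and omit $w$ when $w\equiv1$. Lower order terms are absorbed by means of
\begin{equation}\label{int}
\seq{G_\la}_{\sigma-\theta}\le\delta\seq{G_\la}_\sigma+C_{\delta,\theta}\sup_\la\|G_\la\|_{L^2}\qquad(\theta,\delta>0).
\end{equation}
We absorb terms only for smooth functions. To make all norms finite, we then tacitly replace $m_\la$ by $\min(m_\la,R\la^{s_0})$ and let $R\to\infty$ at the end.

\subsection{Product and commutator estimates}

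The next three lemmas are weighted forms of standard facts of paradifferential calculus; compare \cite[Chapter 2]{BCD}. Throughout, $\sigma$ is an order.

\begin{lemma}\label{dec}
If $f=\sum g_\nu$ and $\|w_\nu^{1/2}\nabla^ig_\nu\|_{L^2}\le\nu^ic_\nu/\sigma_\nu$ for $i=0,K$, then $\seq{\Psi_\la f}_{\sigma,w}\ls\|c\|_{\ell^2}$.
\end{lemma}

\begin{proof}
For $\nu\ge\la$ use $|\Psi_\la g_\nu|\ls A_\la g_\nu$. For $\nu<\la$, write $\psi$ as a sum of $K$-th derivatives of Schwartz functions to get $|\Psi_\la g_\nu|\ls\la^{-K}A_\la\nabla^Kg_\nu$. Then apply \eqref{A} and Young's inequality for sequences.
\end{proof}

If $g_\nu$ has spectrum in $|\xi|\ls\nu$, only the bound with $i=0$ is needed. It follows that $\seq{\Psi_\la f}_{\sigma,w}\ls\|f\|_{\sigma,w}$, and that multiplication by a test function is bounded for this norm. Taking $g_\nu=\Delta_\nu f(\cdot,0)$ and using $|\Delta_\nu f|\ls A_\nu\Delta_\nu f$, we also obtain
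\begin{equation}\label{tr0}
\|f(\cdot,0)\|_{\sigma,w}\ls\|f\|_{\sigma+1/2,w}.
\end{equation}
Let $\tilde S_\mu=\frac12(S_\mu+S_{\mu/2})$ and $T_bg=\sum_\mu\tilde S_\mu b\,\Delta_\mu g$. Then $bg=T_bg+T_gb$, and
\begin{equation}\label{para}
\|T_bg\|_{\sigma,w}\ls\seq{\tilde S_\la b\,\Delta_\la g}_{\sigma,w}\le[b]_\beta\|g\|_{\sigma+\beta,w}.
\end{equation}

For $\gamma\in\{\frac12,1\}$ we write $b\in C^\gamma_w$ if $b$ is bounded and $|b(x)-b(y)|\ls\mu^{-\gamma}w_\mu(x)^{1/2}$ whenever $|x-y|\le1/\mu$. By \eqref{w}, this implies
\begin{equation}\label{osc}
|b(x)-b(y)|\ls\mu^{-\gamma}(1+\mu|x-y|)w_\mu(x)^{1/2}\qquad\text{for all }x,y,\mu .
\end{equation}
This class is preserved by Lipschitz pullbacks and by multiplication by test functions.

\begin{lemma}\label{com}
Let $b\in C^\gamma_w$ and $R_\la(b,g)=\Psi_\la T_bg-b\Psi_\la g$. Then, with constants depending on the $C_w^\gamma$ bound of $b$,
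\[
\seq{R_\la(b,g)}_{\sigma+\gamma}\ls\|g\|_{\sigma,w},\qquad\seq{w_\la^{-1/2}R_\la(b,g)}_{\sigma+\gamma}\ls\|g\|_\sigma .
\]
\end{lemma}

\begin{proof}
We have
\[
R_\la(b,g)(x)=\sum_\mu\int\la^d\psi(\la(x-y))\big(\tilde S_\mu b(y)-b(x)\big)\Delta_\mu g(y)\,dy.
\]
By \eqref{osc}, a term with $\mu\ge\la$ is $O(\la^{-\gamma}w_\la^{1/2}A_\la\Delta_\mu g)$. For $\mu<\la$, the $K$-th derivatives in $y$ of the product of the last two factors are bounded by
\[
C\mu^{K-\gamma}(1+\mu|x-y|)^{d+6}w_\mu(x)^{1/2}A_\mu\Delta_\mu g(x).
\]
By Taylor's formula, such a term is $O(\mu^{-\gamma}(\mu/\la)^Kw_\la^{1/2}A_\mu\Delta_\mu g)$. Now sum, using \eqref{A}.
\end{proof}

The commutator and the symmetric commutator are given by
\begin{equation}\label{sym}
\begin{gathered}
{}[\Psi_\la,b]g=R_\la(b,g)+\Psi_\la T_gb,\\
[\Psi_\la,b,g]:=\Psi_\la(bg)-b\Psi_\la g-g\Psi_\la b=R_\la(b,g)+R_\la(g,b).
\end{gathered}
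\end{equation}
Hence, if $b\in C^{1/2}$ and $\sigma-\frac12$ is also an order,
\begin{equation}\label{half}
\seq{[\Psi_\la,b]g}_\sigma\ls\|b\|_{C^{1/2}}\|g\|_{\sigma-1/2}+[g]_\beta\|b\|_{\sigma+\beta}.
\end{equation}
If $b\in C^1_w$, then $|\tilde S_\mu\nabla b|\ls w_\mu^{1/2}$ by \eqref{osc}. So if in addition $g\in C^1_{w'}$ and $\sigma-1$ is an order,
\begin{equation}\label{null}
\seq{[\Psi_\la,b]\nabla g}_\sigma+\|\nabla b\otimes\nabla g\|_{\sigma-1}\ls\|g\|_{\sigma,w}+\|b\|_{\sigma,w'}.
\end{equation}

\begin{lemma}\label{comp}
Let $\Phi=\mathrm{id}+\rho$, with $\|\nabla\rho\|_{L^\infty}$ below a small absolute constant. Then
\[
\|f\circ\Phi\|_{\sigma,w}\ls\|f\|_{\sigma,w}+[\nabla f]_\beta\|\rho\|_{\sigma+\beta,w}.
\]
Also $\|F(f)\|_\sigma\le C(F,\|f\|_{L^\infty})\|f\|_\sigma$ for smooth $F$ with $F(0)=0$.
\end{lemma}

\begin{proof}
We use Meyer's telescoping series. With $\Phi_\nu=\mathrm{id}+S_\nu\rho$,
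\[
f\circ\Phi=\sum_\nu\Big(\Delta_\nu f\circ\Phi_\nu+\Delta_{2\nu}\rho\cdot\int_0^1\nabla S_\nu f\circ(\Phi_\nu+\tau\Delta_{2\nu}\rho)\,d\tau\Big).
\]
The maps $\Phi_\nu$ are uniformly bi-Lipschitz, $|\Phi-\Phi_\nu|\ls\nu^{-1}$, and $|\nabla^i\Phi_\nu|\ls\nu^{i-1}$ for $i\ge1$. Thus Lemma \ref{dec} applies. It also applies to $F(f)=\sum(F(S_\nu f)-F(S_{\nu/2}f))$.
\end{proof}

\subsection{Extension and flattening}\label{ext}

Let $\cO=\{x_d>h(x')\}$, where $h\in H^{s_0}$ and $\|h\|_{W^{1,\infty}}\le\delta_0$, with $\delta_0$ a small absolute constant. Write $N=(-\nabla h,1)$, $h_\la=\Delta_\la h$ and $\un f(x')=f(x',h(x'))$.

We use a variant of Rychkov's extension operator \cite{Ry}. Fix $\phi\in C_c^\infty(\{|x|<1,\ x_d<-|x'|\})$ with integral one and vanishing moments of orders $1,\dots,K$. Let $J_\la$ be convolution with $\la^d\phi(\la\cdot)$, $J_{1/2}=0$, and $I_\la=J_\la-J_{\la/2}$. The values of $J_\la f$ on $\overline\cO$ depend only on $f|_\cO$. Hence
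\[
Ef=\sum_\la(J_\la+J_{\la/2})(1_\cO I_\la f)
\]
equals $\lim J_\la^2f=f$ on $\cO$. For $f$ defined on $\cO$ we put $\|f\|_{\sigma,w}=\seq{1_\cO I_\la f}_{\sigma,w}$. By Lemma \ref{dec},
\begin{equation}\label{E}
\|Ef\|_{\sigma,w}\ls\|f\|_{\sigma,w}\ls\|F\|_{\sigma,w}\qquad\text{for every extension $F$ of $f$.}
\end{equation}
The same argument in $L^\infty$ shows that $E$ is bounded on $C^\gamma$ for $0<\gamma<2$, $\gamma\ne1$.

Let $\varphi\in C_c^\infty(\R)$ equal $1$ near $0$, and put
\[
\rho(y)=\sum_\la\varphi(\la y_d)h_\la(y'),\qquad\Phi(y)=(y',y_d+\rho(y)),\qquad\mathsf b=\frac{\nabla\rho}{1+\pa_d\rho}.
\]
Summation by parts gives $\|\nabla\rho\|_{L^\infty}\ls\delta_0$. So $\Phi$ maps $\R^d_+$ onto $\cO$, and $(\nabla f)\circ\Phi=(\nabla-\mathsf b\pa_d)(f\circ\Phi)$. Moreover $\mathsf b(y',0)=(\nabla h,0)$, and $\mathsf b\in C^{1/2}$ if $h\in C^{3/2}$. By Lemmas \ref{dec} and \ref{comp},
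\begin{equation}\label{rho}
\|\rho\|_{\sigma+1/2}+\|\mathsf b\|_{\sigma-1/2}\ls\|h\|_\sigma,\qquad\sigma\in\{m,m+\tfrac12\}.
\end{equation}
The displacement $\tilde\rho=-\rho\circ\Phi^{-1}$ of the inverse map satisfies $\|\tilde\rho\|_{\sigma+1/2}\ls\|\rho\|_{\sigma+1/2}+\delta_0\|\tilde\rho\|_{\sigma+1/2}$. For smooth $h$ it therefore obeys the same bound as $\rho$.

\subsection{Trace and Hodge-type elliptic estimates}

\begin{lemma}\label{ell}
Assume that $w\equiv1$, or that we are in case \textup{(b)} and $w_\la\le\la^{1/2}$. With constants depending on $\|h\|_{s_0}$, every $X$ on $\cO$ satisfies
\begin{equation}\label{tr}
\|\un X\|_{m-1/2,w}\ls\|X\|_{m,w}+\|X\|_{s_0}\|h\|_m .
\end{equation}
Let now $h$ be smooth, and let the vector field $X$ and the function $f$ be smooth with bounded support. Then
\begin{equation}\label{hodge}
\|X\|_{m,w}\ls\|(\Div X,\curl X)\|_{m-1,w}+\seq{N\cdot\Delta_\la\un X}_{m-1/2,w}+\|X\|_{s_0}(1+\|h\|_m).
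\end{equation}
If $\un f=0$ and $\Delta f=g$ in $\cO$, with $g$ defined on $\R^d$, then for $\sigma\in\{m+\frac12,m+1\}$
\begin{equation}\label{dir}
\|f\|_\sigma\ls\|g\|_{\sigma-2}+\big(\|f\|_{C^{1+\ep}}+\|g\|_{L^d}\big)\|h\|_{\sigma-1/2}+\|f\|_{L^2}.
\end{equation}
Both \eqref{hodge} and \eqref{dir} also hold on $\cO=\R^d$, without the boundary terms.
\end{lemma}

\begin{proof}
Let $\beta=\frac12$ if $w\equiv1$, and $\beta=\frac14$ otherwise. Then $H^{s_0}\subset C^{1-\beta}$ and $\|\cdot\|_{\sigma+\beta,w}\le\|\cdot\|_{\sigma+1/2}$. So \eqref{tr} follows from Lemma \ref{comp} applied to $EX$, together with \eqref{rho} and \eqref{tr0}.

\emph{Step 1: the half space.} Let $\sigma\in\{m,m+\frac12,m+1\}$, and let $\Delta V=G$ in $\R^d_+$, where $G$ is a distribution on $\R^d$. We claim that, with an absolute constant,
\begin{equation}\label{flat}
\|V\|_{\sigma,w}\ls\|G\|_{\sigma-2,w}+\|V\|_{L^2}+\min\big(\|V(\cdot,0)\|_{\sigma-1/2,w},\|\pa_dV(\cdot,0)\|_{\sigma-3/2,w}\big).
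\end{equation}
By \eqref{A}, $V_1=(1-\Delta)^{-1}(EV-G)$ satisfies $\|V_1\|_{\sigma,w}\ls\|G\|_{\sigma-2,w}+\|V\|_{\sigma-1}$. On $\R^d_+$ we have $V-V_1=e^{-y_d\langle D'\rangle}b$, where $b$ is the trace of $V-V_1$ and also of $-\langle D'\rangle^{-1}\pa_d(V-V_1)$. Cut off $e^{-y_d\langle D'\rangle}\Delta_\nu b$ smoothly in $-1<\nu y_d<0$. The $i$-th derivatives of the resulting function are $O(\nu^i(1+\nu|y_d|)^{-2}A_\nu\Delta_\nu b)$. Lemma \ref{dec} gives $\|V-V_1\|_{\sigma,w}\ls\|b\|_{\sigma-1/2,w}$, and \eqref{flat} follows from \eqref{tr0} and \eqref{int}. For $\cO=\R^d$ only $V_1$ is needed.

\emph{Step 2: proof of \eqref{hodge}.} Let $\mathcal R$ be the right side of \eqref{hodge}, and let $V$ be the extension of $X\circ\Phi$ given by the operator $E$ of the half space. Then $[\nabla V]_\beta\ls\|X\|_{s_0}$. On $\R^d_+$, the divergence and curl of $V$ differ from $E(\Div X,\curl X)\circ\Phi$ by terms $\mathsf b\,\pa_dV$. By Lemma \ref{comp} with exponent $1+\beta$, and by \eqref{para} and \eqref{rho},
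\[
\|(\Div V,\curl V)|_{\R^d_+}\|_{m-1,w}\le C\mathcal R+C'\delta_0\|V\|_{m,w},
\]
with $C'$ absolute. The same bound holds for $\|V_d(\cdot,0)\|_{m-1/2,w}$, because
\[
\Delta_\la\un X_d=N\cdot\Delta_\la\un X+\nabla h\cdot\Delta_\la V'(\cdot,0).
\]
The Laplacian of $V$ is a combination of first derivatives of $\Div V$ and $\curl V$. Apply \eqref{flat} first to $V_d$, with its Dirichlet data. Then apply it to $V_i$, $i<d$, with the Neumann data $\pa_iV_d+(\pa_dV_i-\pa_iV_d)$. For small $\delta_0$ we obtain $\|V\|_{m,w}\ls\mathcal R$. Lemma \ref{comp} applied to $\Phi^{-1}$ gives \eqref{hodge}.

\emph{Step 3: proof of \eqref{dir}.} The extension $V$ of $f\circ\Phi$ is Lipschitz. In $\R_+^d$ it satisfies
\[
\Delta V=\Div\big(F(\nabla\rho)\nabla V\big)+(1+\pa_d\rho)\,g\circ\Phi,
\]
where $F$ is smooth and $F(0)=0$. Bernstein's inequality gives $[\nabla g]_2+[g\circ\Phi]_1\ls\|g\|_{L^d}$. By \eqref{para} and Lemma \ref{comp}, the norm $\|\cdot\|_{\sigma-2}$ of the right side is at most $C'\delta_0\|V\|_\sigma$ plus a multiple of the right side of \eqref{dir}. We conclude as in Step 2.
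\end{proof}

\subsection{Local coordinates}

From now on constants may depend on $\bU_0$. We choose finitely many Cartesian frames, with cylinders $Q_j(\tau)=\{|x'|<\tau r_j,\ |x_d|<\tau r_j\}$, such that the $Q_j(1)$ cover $\overline\Omega_0$ and each $j$ is of one of two kinds.

For an \emph{interior} index, $\overline{Q_j(9)}\subset\Omega_0$, and we put $\cO_j=\R^d$. For a \emph{boundary} index, $\Omega_0\cap Q_j(9)$ is the region above a graph tangent to $\{x_d=0\}$ at the origin. We multiply the graph function by a fixed cutoff, equal to $1$ for $|x'|\le7r_j$ and to $0$ for $|x'|\ge8r_j$. We call the product $h_j$ and put $\cO_j=\{x_d>h_j\}$. The radii $r_j\le1$ are so small that $r_j^{-1}|h_j|+|\nabla h_j|<\delta_0$, and likewise before cutting off. In cases (b) and (c) we also require that $e_j\cdot B_0>0$ on $\overline\Omega_0\cap\overline{Q_j(9)}$ for some unit vector $e_j$.

Fix $\kappa_j\in C_c^\infty(Q_j(1))$ with $\sum\kappa_j=1$ near $\overline\Omega_0$. Fix cutoffs $\chi_j\in C_c^\infty(Q_j(3))$ and $\tilde\chi_j\in C_c^\infty(Q_j(6))$, rescaled from the unit cylinder, that equal $1$ on $Q_j(2)$ and $Q_j(5)$ respectively. They are taken independent of $x_d$ for $|x_d|\le r_j$, so we may also regard them as functions of $x'$.

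Nearby states are described in the same frames. For a function $f$ on $\Omega$, and for two states, put
\[
\bar f=\sum_j\kappa_jE_j(\chi_jf),\qquad\dist_\sigma(\bU,\tilde\bU)=\sum_\pm\|\bar z^\pm-\bar{\tilde z}^\pm\|_\sigma+\sum_j\|h_j-\tilde h_j\|_\sigma .
\]
Then $\bar f$ extends $f$, and $\|\bar f\|_{\sigma,w}\approx\sum_j\|\chi_jf\|_{\sigma,w}$ by \eqref{E}. By \eqref{E} and dominated convergence, $\dist_s$ induces the topology of $\cX^s$ near $\bU_0$. We extend $D^\pm$ to $\R^d$ by using $\bar z^\pm$, and we set
\[
\cN_m=1+\sum_\pm\|\bar z^\pm\|_m+\sum_j\|h_j\|_m,\qquad\cU=\{\bU\in\cX^s:\dist_{s_0}(\bU,\bU_0)<\delta_1\}.
\]
We take $\delta_1$ so small that the above properties persist in $\cU$, and we fix a large frequency $\la_0\ge10/\min r_j$. In cases (b) and (c) we can also arrange that there are $b_*>0$ and test functions $0\le\vartheta_j\le1$ such that, throughout $\cU$,
\begin{equation}\label{trans}
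\begin{gathered}
e_j\cdot\bar B\ge2b_*\ \text{ on }\supp\vartheta_j,\qquad|\bar v-\bar v_0|\le b_*/16,\\
\vartheta_j=1\ \text{ within distance $3/\la_0$ of }\Omega\cap Q_j(2).
\end{gathered}
\end{equation}
All estimates below are uniform in $\cU$. We often drop the index $j$.

\begin{lemma}\label{patch}
For smooth states in $\cU$ and $\sigma\in\{m,m+\frac12\}$, we have $\sum_j\|h_j\|_\sigma\ls1+\sum_j\|\chi_jh_j\|_\sigma$.
\end{lemma}

\begin{proof}
Suppose that $\Gamma$ meets $Q_l(1)\cap Q_j(9)$. Then the two vertical axes make an angle $O(\delta_0)$. In the frame $j$, the graph of $\chi_lh_l$ is therefore the graph of an affine function plus a function $\eta$ of compact support. This function satisfies $\eta=F\circ(\mathrm{id}+\eta\,\mathsf e)$. Here $\mathsf e$ is a bounded constant vector, and $F$ is a multiple of $\chi_lh_l$ composed with an affine map close to an isometry. Lemma \ref{comp} gives $\|\eta\|_\sigma\ls\|\chi_lh_l\|_\sigma+\delta_0\|\eta\|_\sigma$ with an absolute constant. We absorb the last term and sum by a partition of unity.
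\end{proof}

\section{Estimates at a fixed time}

\subsection{H\"older estimates}

\begin{lemma}\label{hold}
In $\cU$, the surface $\Gamma$ is bounded in $C^{3/2+2\ep}$. The pressure is bounded in $C^{3/2}(\overline\Omega)$ in cases \textup{(a)} and \textup{(b)}, and in $C^{1+\ep}(\overline\Omega)$ in case \textup{(c)}.
\end{lemma}

\begin{proof}
In case (a) the bound for $\Gamma$ is the Sobolev embedding. Otherwise let $b=\un{\tilde\chi B}$. Then $b_d=b'\cdot\nabla h$, and $|b'|\gtrsim1$ for $|x'|\le5r$. In case (c) this gives $\pa_1h=b_2/b_1\in C^{1/2+2\ep}$ there. In both cases \eqref{tr} and \eqref{half} yield
\begin{equation}\label{bh}
\seq{b'\cdot\nabla h_\la}_{m-1/2}=\seq{\Delta_\la b_d-[\Delta_\la,b']\cdot\nabla h}_{m-1/2}\ls\cN_m .
\end{equation}
Consider case (b). Since $b\in C^{1/2}$, the function $G=S_\la b'\cdot\nabla h_\la$ satisfies $\|G\|_{L^2}\ls\la^{1/2-s_0}$. Let $\la$ be large and $|x'|\le4r$. The integral curve $\gamma$ of $S_\la b'$ through $x'$ has almost constant velocity on a parameter interval of fixed length. If $F$ has spectrum in $|\xi|\ls\la$, then $|F|^2\ls A_\la(F^2)$, and hence $\int_\gamma|F|^2\ls\la^{d-2}\|F\|_{L^2}^2$. Applying this to $h_\la$ and $G$, we find
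\[
|h_\la(x')|^2\ls\int_\gamma\big(|h_\la|^2+|h_\la||G|\big)\ls\la^{d-3/2-2s_0}=\la^{-3-4\ep}.
\]
Thus $h\in C^{3/2+2\ep}$ on $|x'|\le3r$, and these pieces cover $\Gamma$.

The right side of \eqref{peq} is bounded in $L^{2d}$ in cases (a) and (b), and in $L^{2/(1-4\ep)}$ in case (c). The bounds for $P$ follow from the $C^{1,\gamma}$ estimate for the Dirichlet problem \cite[Section 8.11]{GT}.
\end{proof}

By compactness and the uniqueness for \eqref{peq}, $\nabla\bar P$ depends continuously on the state, from $\dist_{s_0}$ to $L^\infty$. After decreasing $\delta_1$, the condition \eqref{taylor} thus holds uniformly in $\cU$. Moreover, for any two states in $\cU$, we have $P\approx\dist(\cdot,\Gamma)$ on $\Omega\setminus\tilde\Omega$.

\subsection{Approximation by smooth states}

As in \cite{IPTT,HY}, we regularize and then restore the tangency of $B$.

\begin{lemma}\label{dense}
Every state in $\cU$ is a limit in $\cX^s$ of $C^\infty$ states.
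\end{lemma}

\begin{proof}
Convolution with the Bogovski\u{\i}-type kernel $\mathsf k(x)=x\int_{\la_0}^\infty\phi(\tau x)\tau^{d-1}d\tau$ gains one derivative, and $\Div(\mathsf k*g)=g-J_{\la_0}g$. Put $\hat B=\bar B-\sum_j\mathsf k*(\kappa_j\Div\bar B)$, each term being taken in its own frame. In view of the support of $\phi$, this is an $H^s$ extension of $B$ that is divergence free near $\overline\Omega$. Define $\hat v$ likewise, and put $v^\la=J_\la\hat v$ and $B^\la=J_\la\hat B$ in one fixed frame.

Write $\Gamma=\{y_d=\eta(y')\}$ in collar coordinates over a $C^\infty$ hypersurface. Let $\Gamma^\la$ be the graph of $\eta^\la=S_\la\eta$, where $S_\la$ is defined by a partition of unity. Then $\Gamma^\la\to\Gamma$ in $H^s$, and the $H^{s+1/2}$ norm of $\Gamma^\la$ is $O(\la^{1/2})$. Let $b$ and $b^\la$ be the collar components of $B|_\Gamma$ and $B^\la|_{\Gamma^\la}$. By \eqref{tr} the trace operators are uniformly bounded, so $b^\la\to b$ in $H^{s-1/2}$. Since $\hat B$ and $\nabla\eta$ lie in $C^{1/2+2\ep}$, both $b^\la-b$ and $\nabla(\eta^\la-\eta)$ are $O(\la^{-1/2-\ep})$ in $C^\ep$. The same is therefore true of the defect
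\[
b^\la_d-(b^\la)'\cdot\nabla\eta^\la=(b^\la_d-S_\la b_d)+[S_\la,b'\cdot\nabla]\eta-(b^\la-b)'\cdot\nabla\eta^\la .
\]
This defect also tends to zero in $H^{s-1/2}$. For the first term on the right this is clear, and for the third it follows from \eqref{para}. For the second, note that $[S_\la,\tilde S_\mu b']\Delta_\mu g$ vanishes for $\mu\ll\la$. Otherwise it has frequency $\ls\la$ and $L^2$ norm $\ls\la^{-1/2}\|\Delta_\mu g\|_{L^2}$. With \eqref{para}, this shows that the operators $[S_\la,b'\cdot\nabla]$ are uniformly bounded from $H^s$ to $H^{s-1/2}$. They tend to zero on $C^\infty$ functions, hence on $\eta$.

In the domain bounded by $\Gamma^\la$, let $X$ be the gradient of a harmonic function with $X\cdot n=B^\la\cdot n$. The $C^{1,\ep}$ estimate for the Neumann problem \cite{Lie} gives $\|X\|_{L^\infty}\ls\la^{-1/2-\ep}$. In a boundary frame, $N\cdot\un X$ is the reparametrized defect times a factor that is bounded in $L^\infty$ and is $O(\la^{1/2})$ in $H^{s-1/2}$. So $\chi N\cdot\un X\to0$ in $H^{s-1/2}$, and \eqref{half} gives
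\[
\seq{N\cdot\Delta_\mu\un{\chi X}}_{s-1/2}\ls o(1)+\|\un{\chi X}\|_{s-1}+\la^{1/2}\|X\|_{L^\infty}.
\]
Apply \eqref{hodge} to each $\chi_jX$, and absorb the lower order terms by \eqref{tr} and \eqref{int}. This shows that $\|\bar X\|_s\to0$. The states $(v^\la,B^\la-X,\Gamma^\la)$ converge as required, and they satisfy \eqref{taylor} for large $\la$.
\end{proof}

\subsection{Pressure estimates}

Let $q=-\pa_i\bar z^+_l\pa_l\bar z^-_i$. We apply \eqref{dir} to $\chi_jP$, with $g=\chi_jq+2\nabla\chi_j\cdot\nabla\bar P+\bar P\Delta\chi_j$. Summing over $j$ and using \eqref{int}, we get for smooth states
\begin{equation}\label{P0}
\|\bar P\|_\sigma\ls1+\|q\|_{\sigma-2}+\sum_j\|h_j\|_{\sigma-1/2},\qquad\sigma\in\{m+\tfrac12,m+1\}.
\end{equation}
Since $[\nabla\bar z^\pm]_{1/2}\ls1$, \eqref{para} gives $\|q\|_{m-3/2}\ls\cN_m$. Hence
\begin{equation}\label{P}
\|\bar P\|_{m+1/2}\ls\cN_m .
\end{equation}
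By Lemma \ref{dense}, it follows that $\|\bar P\|_{s_0+1/2}\ls1$ for all states in $\cU$.

In a boundary frame put $a=\un{\pa_d(\tilde\chi P)}$, so that $\un{\nabla(\tilde\chi P)}=aN$. Let
\[
\Lambda(p,\xi)=\sqrt{(1+|p|^2)|\xi|^2-(p\cdot\xi)^2}
\]
be the principal symbol of the Dirichlet--Neumann operator. By $\Lambda(\nabla h,D)f$ we mean the function whose value at $x'$ is $\Lambda(p,D)f(x')$ with $p=\nabla h(x')$. Whenever this symbol occurs, sums run over $\la\ge2$.

\begin{proposition}\label{paral}
For smooth states in $\cU$, in cases \textup{(a)} and \textup{(b)},
\[
\seq{N\cdot\Delta_\la(aN)-a\Lambda(\nabla h,D)h_\la}_{m-1/2}\ls\cN_m+\|q\|_{m-1}.
\]
\end{proposition}

\begin{proof}
Let $Y=\nabla(\tilde\chi\bar P)\circ\Phi$ and $g=\tilde\chi q+2\nabla\tilde\chi\cdot\nabla\bar P+\bar P\Delta\tilde\chi$. Then $Y$ is bounded in $C^{1/2}$, $g$ is bounded in $L^{2d}$, and $Y(\cdot,0)=aN$. By Lemma \ref{comp}, \eqref{tr0} and \eqref{P},
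\[
\|Y\|_{m-1/2}+\|a\|_{m-1}\ls\cN_m,\qquad\|g\circ\Phi\|_{m-1}\ls\cN_m+\|q\|_{m-1}.
\]
Let $\Delta'_\la$ be the dyadic projection in $y'$ alone, and $X=\Delta'_\la Y$. Let $G_\la$ denote the divergence and curl of $X$ in $\R^d_+$ with respect to $\nabla-\mathsf b\pa_d$. It consists of $\Delta'_\la(g\circ\Phi)$ and of terms
\[
[\Delta'_\la,\mathsf b]\pa_dY=\Delta'_\la T_{\pa_dY}\mathsf b+\sum_{\mu\gtrsim\la}\Big([\Delta'_\la,\tilde S_\mu\mathsf b]+(\tilde S_\mu\mathsf b-\mathsf b)\Delta'_\la\Big)\Delta_\mu\pa_dY .
\]
The operators in parentheses have norm $O(\la^{-1/2})$ on $L^2$, and $[\pa_dY]_{1/2}\ls1$. Therefore
\[
\seq{G_\la}_{m-1}\ls\cN_m+\|q\|_{m-1}.
\]

Fix $x'$ and freeze the coefficients at $p=\nabla h(x')$. The quantities
\[
g_p=\nabla'\cdot X'+\pa_d(X_d-p\cdot X'),\qquad\omega_p=\pa_d(X'+pX_d)-\nabla'X_d
\]
are $O(|G_\la|+|y-(x',0)|^{1/2}|\pa_dX|)$. Put $\varkappa=(\Lambda+ip\cdot\xi)/(1+|p|^2)$ and $\ell=i\xi/\varkappa-p$. Then $\operatorname{Re}\varkappa\gtrsim|\xi|$ and $-i\xi\cdot\ell=\Lambda$. Taking the Fourier transform in $y'$, one checks that
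\[
(\pa_d-\varkappa)\big(\hat X_d-p\cdot\hat X'-\ell\cdot(\hat X'+p\hat X_d)\big)=\hat g_p-\ell\cdot\hat\omega_p .
\]
Integrate this against $e^{-\varkappa y_d}$ over $y_d>0$. Since $|\xi|\approx\la$, we obtain
\[
\big|X_d-p\cdot X'-\ell(p,D)\cdot(X'+pX_d)\big|(x',0)\ls\int_{\R^d_+}\frac{\la^{d-1}\big(|G_\la|+\la^{-1/2}|\pa_dX|\big)}{(1+\la|y-(x',0)|)^{d+1}}\,dy .
\]
By Schur's test, the $L^2(dx')$ norm of the right side is $\ls\la^{-1/2}\|G_\la\|_{L^2}+\la^{-1}\|\pa_dX\|_{L^2}$. Its contribution thus has the required bound.

At $(x',0)$ we have $X_d-p\cdot X'=N\cdot\Delta_\la(aN)$. On $y_d=0$,
\[
X'+pX_d=-a(x')\nabla h_\la-[\Delta_\la,a,\nabla h]-(a-a(x'))\nabla h_\la-(\nabla h-p)\Delta_\la a.
\]
Apply $\ell(p,D)$, cut off to $|\xi|\approx\la$, and evaluate at $x'$. The first term gives $a\Lambda(\nabla h,D)h_\la$. The other terms are bounded by a multiple of
\[
A_\la[\Delta_\la,a,\nabla h]+\la^{-1/2}A_\la\big(|\nabla h_\la|+|\Delta_\la a|\big).
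\]
Since $a,\nabla h\in C^{1/2}$ and $\|(a,\nabla h)\|_{m-1}\ls\cN_m$, the proposition follows from \eqref{sym} and Lemma \ref{com}.
\end{proof}

\section{Construction of the ghost weight}

\subsection{Majorants for the gradients}

Let $\Psi_\la$ be $I_\la$ or $\la^{-1}\pa_iI_\la$. By \eqref{els}, in $\cO$ we have
\begin{equation}\label{loc}
D^\mp\Psi_\la(\chi z^\pm)=-\Psi_\la\nabla(\chi P)+\Psi_\la\big(z^\pm(z^\mp\cdot\nabla\chi)+P\nabla\chi\big)-[\Psi_\la,\bar z^\mp]\cdot\nabla(\chi\bar z^\pm).
\end{equation}
For $\la\ge\la_0$, the function $\Psi_\la(\chi z^\pm)$ is supported in $Q(4)$. There $\cO=\Omega$, and $D^\mp$ is divergence free and tangent to the moving boundary.

\begin{proposition}\label{ghost}
In cases \textup{(a)} and \textup{(b)} there is $0<T_1\le1$ with the following property. For every solution that stays in $\cU$ on $[0,T]$, $T\le T_1$, there are functions $W^\pm\ge1$ and $\Theta$ on $[0,T]\times\R^d$ such that the statements below hold, with $W=W^++W^-$.

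\textup{(i)} At each time, for all $x,y$ and $\varrho>0$, and with $C_0$ absolute,
\begin{equation}\label{A1}
\fint_{B_\varrho(y)}W^\pm\le C_0\big(1+|x-y|/\varrho\big)W^\pm(x).
\end{equation}
Up to a constant, the same bound holds for $\varrho^{1-d}\int_{\Sigma\cap B_\varrho(y)}W^\pm$, where $\Sigma$ is the surface of any state in $\cU$. Moreover $\int Wf^2\ls\|f\|_{L^2}\|f\|_{H^1}$.

\textup{(ii)} The families $w^\pm_\la(x)=\min\big(\fint_{B_{1/\la}(x)}W^\pm,\la^{1/2}\big)$ are weights, $w_\la^\pm\ls W^\pm$, and $\bar z^\pm\in C^1_{w^\pm}$. Furthermore
\begin{equation}\label{grad}
|\nabla\bar z^\pm|^2\ls W^\pm,\qquad|\nabla\bar z^\pm(x)-\nabla\bar z^\pm(y)|\ls|x-y|^\ep\big(W(x)+W(y)\big)^{1/2}.
\end{equation}

\textup{(iii)} $\Theta$ lies in $W^{1,1}_{\mathrm{loc}}$ and is bounded in $C^\ep$, in space and time. It satisfies
\begin{equation}\label{Theta}
D^\pm\Theta\ge b_*W^\pm-C,\qquad|\nabla\Theta|\le2W+C,\qquad|\Theta(x)-\Theta(y)|\ls|x-y|W(x).
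\end{equation}
Inequalities involving derivatives hold almost everywhere. For smooth solutions, $W^\pm$ is continuous and $\Theta\in C^1$.
\end{proposition}

\begin{proof}
In case (a) take $W^\pm=1$, $\Theta=0$ and $b_*=1$. Consider case (b). Write
\[
\bar z^\pm=\sum_\la g^\pm_\la,\qquad g^\pm_\la=\sum_j\kappa_j(J_\la+J_{\la/2})(1_{\cO_j}f^\pm_{j,\la}),\qquad f^\pm_{j,\la}=I_\la(\chi_jz^\pm).
\]
By \eqref{loc}, \eqref{half} and the bound $\|\bar P\|_{s_0+1/2}\ls1$,
\begin{equation}\label{fl}
\|f^\pm_{j,\la}\|_{L^2(\cO_j)}\ls\la^{-s_0},\qquad\|D^\mp f^\pm_{j,\la}\|_{L^2(\cO_j)}\ls\la^{1/2-s_0},\qquad|\nabla^ig_\la^\pm|\ls\la^{i-3/4-2\ep}.
\end{equation}
Let $\nu$ be large, $z_{(\nu)}^\pm=\sum_{\la\le\nu}g^\pm_\la$ and $D^\pm_\nu=\pa_t+z^\pm_{(\nu)}\cdot\nabla$. Define the inverse flows $u^\pm$ by $D^\mp_\nu u^\pm=0$ and $u^\pm(0,x)=x$. Assume for the moment that
\begin{equation}\label{boot}
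|\nabla u^\pm-\mathrm{Id}|\le\delta_2\quad\text{on }[0,T]\times\R^d,
\end{equation}
where $\delta_2\le\frac12$ is such that $\delta_2(1+\|\bar B\|_{L^\infty})\le b_*/2$ throughout $\cU$.

\emph{Step 1: the profile.} Fix $0\le\eta\in C_c^\infty(\R)$ with $\eta=1$ on $[-10,10]$. For $\la_0\le\la\le\nu$ and $c\in\R$ put
\[
M_\la(c)=\la^{d+2}\sum_{j,\pm}\ \sup_{t\le T}\int_{\cO_j(t)}\eta\big(\la(e_j\cdot u^\pm-c)\big)|f^\pm_{j,\la}|^2\,dx .
\]
The time derivative of the integral is obtained by applying $D^\mp$ to the integrand. We bound the supremum by the initial value plus the total variation, and integrate in $c$. With $f=f^\pm_{j,\la}$ and norms in $L^2(\cO_j)$, this gives
\begin{equation}\label{slab}
\int_\R M_\la\ls\la^{d+1}\sum_{j,\pm}\Big(\|f(0)\|^2+\int_0^T\big(\|f\|\|D^\mp f\|+\la\|D^\mp u^\pm\|_{L^\infty}\|f\|^2\big)dt\Big).
\end{equation}
Here $|D^\mp u^\pm|\ls|\bar z^\mp-z^\mp_{(\nu)}|\ls\la^{-1/2}$. So \eqref{fl} yields $\int M_\la\ls\la^{d+3/2-2s_0}=\la^{-4\ep}$. Define
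\[
M=|\cdot|^{\ep-1}*\sum_{\la_0\le\la\le\nu}\la^{3\ep}M_\la .
\]
For every compact interval $I$,
\begin{equation}\label{M}
\fint_IM\le C_\ep\inf_IM,\qquad\int_IM\ls|I|^\ep,
\end{equation}
because both inequalities hold for all translates of $|c|^{\ep-1}$. With a large constant $C_1$, set
\[
W^\pm=C_1+\sum_j\vartheta_j\,M(e_j\cdot u^\pm),\qquad\Theta=\sum_j\vartheta_j\int_{e_j\cdot u^-}^{e_j\cdot u^+}M(c)\,dc .
\]

\emph{Step 2: proof of \textup{(i)}.} Along lines parallel to $e_j$, the phase $e_j\cdot u^\pm$ increases at a rate between $\frac12$ and $\frac32$. Hence the mean of $M(e_j\cdot u^\pm)$ over $B_\varrho(y)$ is at most an absolute constant times $\fint_IM$, where $I$ has center $e_j\cdot u^\pm(y)$ and length $4\varrho$. Enlarging $I$ so that it contains $e_j\cdot u^\pm(x)$, we get from \eqref{M}
\[
\fint_IM\le C_\ep(1+|x-y|/\varrho)\,M(e_j\cdot u^\pm(x)).
\]
On the ball, $\vartheta_j\le\vartheta_j(x)+C(1+|x-y|/\varrho)\min(1,\varrho)$, while $\min(1,\varrho)\fint_IM\ls1$. This proves \eqref{A1} with an absolute $C_0$, once $C_1$ is large.

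Near a point of $\Sigma\cap\supp\vartheta_j$, the surface $\Sigma$ is foliated by parallel plane sections whose tangents are close to the direction of its own magnetic field at that point. By \eqref{trans} and \eqref{boot}, the phase increases along these curves at a rate bounded below. The surface estimate follows in the same way. Finally, $\vartheta_jM(e_j\cdot u^\pm)$ has bounded integral on every line parallel to $e_j$. The inequality $\sup_\R f^2\le2\int_\R|ff'|$ then gives the last assertion of (i).

\emph{Step 3: the pointwise bound.} Let $\la_0\le\la\le\nu$, $|x-y|\le1/\la$ and $|c-e_j\cdot u^\pm(y)|\le1/\la$. The cutoff in the definition of $M_\la(c)$ equals $1$ on $B_{2/\la}(x)$. Let $g$ be the $j$-th term of $g_\la^\pm$. By the Cauchy--Schwarz inequality, $|\nabla^ig(x)|^2\ls\la^{2i-2}M_\la(c)$. Averaging over $c$ gives
\[
|\nabla^ig(x)|^2\ls\la^{2i-2+\ep}\big(|\cdot|^{\ep-1}*M_\la\big)(e_j\cdot u^\pm(y))\le\la^{2i-2-2\ep}M(e_j\cdot u^\pm(y)).
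\]
If $x\in\supp g$, then $\vartheta_j(y)=1$ by \eqref{trans}. We average over $y$ and combine the result with the last bound in \eqref{fl}. This yields
\begin{equation}\label{gl}
|\nabla^ig^\pm_\la|\ls\la^{i-1-\ep}(w^\pm_\la)^{1/2},\qquad i=0,1,2,
\end{equation}
which is trivial for $\la<\la_0$. By \eqref{A1}, $w^\pm$ is a weight and $w^\pm_\la\ls W^\pm$. In particular $|\nabla z^\pm_{(\nu)}|^2\ls W^\pm$.

\emph{Step 4: closing the bootstrap.} The $C^\ep$ bound for $\Theta$ and the last two inequalities in \eqref{Theta} follow from \eqref{boot} and \eqref{M}. Since $D_\nu^\mp u^\pm=0$, we have for large $\nu$
\[
D^\pm_\nu\Theta=\sum_j\vartheta_jM(e_j\cdot u^\pm)\,\big(z^+_{(\nu)}-z^-_{(\nu)}\big)\cdot\nabla(e_j\cdot u^\pm)+O(1)\ge b_*W^\pm-C,
\]
by \eqref{trans} and \eqref{boot}. Along each trajectory of $z^\pm_{(\nu)}$, therefore,
\[
\int_0^T|\nabla z^\pm_{(\nu)}|\,dt\ls\int_0^TW^\pm\,dt\ls T^\ep .
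\]
Hence $|\nabla u^\pm-\mathrm{Id}|\ls T^\ep$. By continuity in $T$, \eqref{boot} holds for $T\le T_1$, with $T_1$ independent of $\nu$ and of the solution.

\emph{Step 5: the limit.} Along a subsequence $\nu\to\infty$, the inverse flows converge to Lipschitz maps $u^\pm$ that satisfy \eqref{boot} and $D^\mp u^\pm=0$. We repeat the construction with these maps and with $\nu=\infty$. This gives (i), (iii), and \eqref{gl} for all $\la$.

Let $|x-y|\le1/\mu$. By \eqref{gl} and \eqref{w},
\[
|\bar z^\pm(x)-\bar z^\pm(y)|\ls w_\mu^\pm(x)^{1/2}\Big(\sum_{\la\le\mu}\mu^{-1}\la^{-\ep}+\sum_{\la>\mu}\la^{-1}(\la/\mu)^{1/2}\Big)\ls\mu^{-1}w^\pm_\mu(x)^{1/2}.
\]
The same splitting, applied to $\nabla g_\la^\pm$, gives \eqref{grad}. For a smooth solution, $u^\pm\in C^1$ and $\sum\la^{3\ep}M_\la$ is bounded with compact support, so that $M$ is continuous.
\end{proof}

\subsection{The material derivative of the pressure}

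In a bounded $C^{1,1/2}$ domain, the Green function satisfies the classical estimate
\begin{equation}\label{green}
|\nabla_yG(x,y)|\ls\dist(x,\Gamma)\,|x-y|^{-d}.
\end{equation}
In every dimension this follows, by interior estimates, from $G(x,y)\ls\dist(x,\Gamma)\dist(y,\Gamma)|x-y|^{-d}$; see \cite{Wi}.

\begin{proposition}\label{DtP}
Under the assumptions of Proposition \ref{ghost}, $P$ is Lipschitz in $(t,x)$ and
\[
|D_tP|\ls W\dist(\cdot,\Gamma(t)).
\]
For smooth solutions, it follows that $|D_t\nabla P|\ls W$ on $\Gamma(t)$.
\end{proposition}

\begin{proof}
Let $\pi_\tau$ and $y^\pm_\tau$ be the difference quotients in time of $P$ and $z^\pm$, defined on $\Omega(t)\cap\Omega(t+\tau)$. By \eqref{els}, $\nabla_{t,x}z^\pm\in L^\infty_tL^{4d}_x$. Reflecting $z^\pm$ across the moving graphs, we see that $y_\tau^\pm$ is bounded in $L^{4d}$. Thus
\[
\Delta\pi_\tau=-\Div\big(y^-_\tau\cdot\nabla z^+(t)+y^+_\tau\cdot\nabla z^-(t+\tau)\big)
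\]
is the divergence of a field bounded in $L^{2d}$. By \eqref{bc} and the continuity of $\nabla P$, the boundary values of $\pi_\tau$ are bounded and equal $-v\cdot\nabla P+o(1)$ uniformly. The maximum principle and the boundary oscillation estimate \cite[Theorems 8.16 and 8.27]{GT} apply uniformly in $\tau$. They show that $P$ is Lipschitz in time and that $D_tP$ vanishes continuously on $\Gamma(t)$.

Letting $\tau\to0$ and adding $\Delta(v\cdot\nabla P)$, we obtain $\Delta D_tP=\Div F$ with
\[
F=(\nabla v+\nabla v^T)\nabla P+v\Delta P-\pa_tz^-\cdot\nabla z^+-\pa_tz^+\cdot\nabla z^- .
\]
By \eqref{els} and \eqref{peq}, $F$ is a polynomial of degree two in $\nabla z^\pm$ with coefficients bounded in $C^\ep$. So \eqref{grad} gives $|F(x)-F(y)|\ls|x-y|^\ep(W(x)+W(y))$. Since $\int_\Omega\nabla_yG\,dy=0$, \eqref{green} and \eqref{A1} imply
\[
|D_tP(x)|\ls\dist(x,\Gamma)\int_\Omega|x-y|^{\ep-d}\big(W(x)+W(y)\big)dy\ls\dist(x,\Gamma)\,W(x).
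\]
The last assertion follows from $D_t\pa_iP=\pa_iD_tP-\pa_iv\cdot\nabla P$ and the continuity of $W$.
\end{proof}

\section{A priori estimates}

\begin{theorem}\label{apriori}
In each of the three cases there is $T_1>0$ such that every smooth solution that stays in $\cU$ on $[0,T]$, $T\le T_1$, satisfies
\[
\sup_{t\in[0,T]}\cN_m(t)\ls\cN_m(0)\qquad\text{for all admissible }m .
\]
\end{theorem}

We treat cases (a) and (b) first, and case (c) in Section \ref{2d}. Define
\[
\cF_m=\|\bar z^+\|_{m,w^-}+\|\bar z^-\|_{m,w^+},\qquad\mathfrak R(t)=\cN_m(0)^2+\int_0^t\cN_m(\cN_m+\cF_m)\,d\tau .
\]
By \eqref{null} and Proposition \ref{ghost}(ii),
\begin{equation}\label{bil}
\|q\|_{m-1}+\seq{[\Psi_\la,\bar z^\mp]\cdot\nabla(\chi\bar z^\pm)}_m\ls\cF_m .
\end{equation}
The frequencies $\la<\la_0$ contribute $O(1)$ to all norms below, so we only consider $\la\ge\la_0$.

\subsection{Curl estimates}

\begin{proposition}\label{curl}
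For every $j$,
\[
\|\curl(\chi z^\pm)(t)\|_{m-1}^2+\int_0^t\|\curl(\chi z^\pm)\|_{m-1,w^\mp}^2\,d\tau\ls\mathfrak R(t).
\]
\end{proposition}

\begin{proof}
Let $\omega_\la=I_\la\curl(\chi z^\pm)$. The first term on the right of \eqref{loc} drops out of its equation. So \eqref{P} and \eqref{bil} give $\seq{1_\cO D^\mp\omega_\la}_{m-1}\ls\cN_m+\cF_m$. By \eqref{Theta},
\[
\frac d{dt}\int_\cO e^{-\Theta}|\omega_\la|^2+b_*\int_\cO e^{-\Theta}W^\mp|\omega_\la|^2\ls\int_\cO\big(|\omega_\la|^2+|\omega_\la||D^\mp\omega_\la|\big).
\]
Multiply by $m_\la^2\la^{-2}$, sum, integrate in time, and use $w^\mp_\la\ls W^\mp$.
\end{proof}

\subsection{Boundary energy estimates}

Fix a boundary index. We regard $W^\pm$, $w^\pm$ and $\Theta$ as functions of $(t,x')$ by restricting them to the graph. Let $Z^\pm=\un{\tilde\chi z^\pm}$ and $Z=\frac12(Z^++Z^-)$. Then $Z^\pm\in C^1_{w^\pm}$ and $|\nabla Z^\pm|^2\ls W^\pm$. By \eqref{tr},
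\begin{equation}\label{Z}
\|Z^\pm\|_{m-1/2}\ls\cN_m,\qquad\|Z^\pm\|_{m-1/2,w^\mp}\ls\cN_m+\cF_m .
\end{equation}
In this subsection $D^\pm=\pa_t+(Z^\pm)'\cdot\nabla$. For $|x'|\le5r$ these are the restrictions of the previous operators to $\Gamma$, and
\begin{equation}\label{beq}
\pa_th=Z^\pm\cdot N,\qquad D^\pm\pa_ih=\pa_iZ^\pm\cdot N,\qquad D^\mp Z^\pm=-aN.
\end{equation}
Elsewhere the first and third equations hold up to errors bounded in $L^2$. After localization to frequency $\la$, these errors are $O(\la^{-\infty})$ near $\supp\chi$, and we omit them.

Let $\psi\in C_c^\infty(\R^{d-1}\setminus\{0\})$ be real and even, with $\psi(D/\la)\Delta_\la=\Delta_\la$. Let $k_\la(p,\cdot)$ be the convolution kernel of $\Lambda(p,D)^{1/2}\psi(D/\la)$. It is real and even. Both $k_\la$ and $\nabla_pk_\la$ are $O(\la^{d-1/2}(1+\la|\cdot|)^{-R})$ for every $R$. We define
\[
\mathcal Q_\la f(x')=\int k_\la(\nabla h(x'),x'-y')f(y')\,dy',\qquad\theta_\la=\mathcal Q_\la h_\la,\qquad\zeta^\pm_\la=N\cdot\Delta_\la Z^\pm .
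\]
Then $\seq{(\theta_\la,\zeta_\la^\pm)}_{m-1/2}\ls\cN_m$. In a composition of two such operators, we may freeze $\nabla h$ at $x'$ at the cost of a factor $|x'-y'|^{1/2}$ in the kernel of the error. We do this for $\mathcal Q_\la^*\mathcal Q_\la$, and for the product of $\Lambda(\nabla h,D)^{-1/2}\psi(D/\la)$ with $\mathcal Q_\la$. The result is
\begin{equation}\label{QQ}
|\mathcal Q_\la^*\theta_\la-\Lambda(\nabla h,D)h_\la|\ls\la^{1/2}A_\la h_\la,\qquad\la^{1/2}|h_\la|\ls A_\la\theta_\la+A_\la h_\la .
\end{equation}

\begin{proposition}\label{bdry}
It holds that
\[
\seq{\chi(\theta_\la,\zeta^+_\la,\zeta^-_\la)(t)}_{m-1/2}^2+\sum_\pm\int_0^t\seq{\chi\zeta^\pm_\la}^2_{m-1/2,w^\mp}\,d\tau\ls\mathfrak R(t).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the symmetric system.} We claim that on $\supp\chi$
\begin{equation}\label{sys}
\begin{aligned}
D^\mp\zeta^\pm_\la&=-a\mathcal Q_\la^*\theta_\la+O\big(F_\la+(W^\mp)^{1/2}G_\la\big),\\
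D_t\theta_\la&=\tfrac12\mathcal Q_\la(\zeta^+_\la+\zeta^-_\la)+O\big(W^{1/2}G_\la\big),
\end{aligned}
\end{equation}
where $\seq{F_\la}_{m-1/2}\ls\cN_m+\cF_m$ and $\seq{G_\la}_{m-1/2}\ls\cN_m$. Indeed, by \eqref{beq},
\[
D^\mp\zeta_\la^\pm=-N\cdot\Delta_\la(aN)-N\cdot\big([\Delta_\la,(Z^\mp)']\cdot\nabla Z^\pm\big)+D^\mp N\cdot\Delta_\la Z^\pm .
\]
The first term is $-a\mathcal Q_\la^*\theta_\la+O(F_\la)$, by Proposition \ref{paral}, \eqref{bil} and \eqref{QQ}. The second is $O(F_\la)$, by \eqref{null} and \eqref{Z}. In the third, $|D^\mp N|^2\ls W^\mp$ by \eqref{beq}.

Next,
\[
D_th_\la=\tfrac12(\zeta_\la^++\zeta_\la^-)-[\Delta_\la,Z',\nabla h].
\]
Let $w=w^++w^-$. We have $Z\in C^1_w$ and $\nabla h\in C^{1/2}$, so \eqref{sym} and Lemma \ref{com} give
\[
\seq{w_\la^{-1/2}[\Delta_\la,Z',\nabla h]}_m\ls\cN_m.
\]
By \eqref{w}, $\mathcal Q_\la$ maps this commutator to $O(w_\la^{1/2}G_\la)$. Finally,
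\[
[D_t,\mathcal Q_\la]h_\la(x')=\int\Big(D_t\nabla h(x')\cdot\nabla_pk_\la\;h_\la(y')+k_\la\,\big(Z'(x')-Z'(y')\big)\cdot\nabla h_\la(y')\Big)dy'.
\]
This is $O(W^{1/2}\la^{1/2}A_\la h_\la)$ by \eqref{beq} and \eqref{osc}. The claim follows.

\emph{Step 2: the energy.} Let $\alpha=e^{-L\Theta}$ and
\[
\mathcal E_\la=\int\chi^2\alpha\big(\tfrac12|\zeta^+_\la|^2+\tfrac12|\zeta^-_\la|^2+a\theta_\la^2\big)dx',\qquad
\mathcal H_\la=\int\chi^2\big(W^-|\zeta_\la^+|^2+W^+|\zeta^-_\la|^2+W\theta_\la^2\big)dx'.
\]
We differentiate the three parts of $\mathcal E_\la$ along $D^-$, $D^+$ and $D_t$ respectively. On $\supp\chi$ we have $a\gtrsim1$ and $|\nabla\cdot(Z^\pm)'|\ls W^\pm$. Proposition \ref{DtP} gives $|D_ta|\ls W$. By \eqref{Theta}, we can fix $L$ so large that the terms containing these derivatives are dominated by those in which the derivative falls on $\alpha$. Using \eqref{sys} and Young's inequality, we obtain for some $c>0$
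\[
\frac d{dt}\mathcal E_\la+c\,\mathcal H_\la\le\mathcal C_\la+C\big(n_\la^2+n_\la\|F_\la\|_{L^2}+\|G_\la\|_{L^2}^2\big),\qquad n_\la=\|(\theta_\la,\zeta^+_\la,\zeta_\la^-)\|_{L^2}.
\]
Here, with $\gamma=\chi^2a\alpha$ and $\zeta=\zeta_\la^++\zeta_\la^-$,
\begin{align*}
\mathcal C_\la&=\int\gamma\,\big(\theta_\la\mathcal Q_\la\zeta-\zeta\mathcal Q_\la^*\theta_\la\big)dx'\\
&=\iint\big(\gamma(x')-\gamma(y')\big)k_\la(\nabla h(x'),x'-y')\,\theta_\la(x')\zeta(y')\,dy'dx'.
\end{align*}
Since $\Theta$ is bounded, the last inequality in \eqref{Theta} gives $|\alpha(x')-\alpha(y')|^2\ls|x'-y'|W(x')$. As $a\in C^{1/2}$, it follows that
\[
|\gamma(x')-\gamma(y')|\ls|x'-y'|^{1/2}\big(1+\chi(x')W(x')^{1/2}\big).
\]
Therefore $|\mathcal C_\la|\ls n_\la^2+n_\la\mathcal H_\la^{1/2}$, and the last term is absorbed. Multiply by $m_\la^2\la^{-1}$, sum, and integrate in time.
\end{proof}

\subsection{Synthesis}

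\begin{proof}[Proof of Theorem \ref{apriori} in cases \textup{(a)} and \textup{(b)}]
Multiply the second inequality in \eqref{QQ} by $\chi$, and commute $\chi$ with $A_\la$ and $\Delta_\la$. This gives
\[
\|\chi h\|_m\ls\seq{\chi\theta_\la}_{m-1/2}+\|h\|_{m-1/2}+1.
\]
By Lemma \ref{patch}, \eqref{int} and Proposition \ref{bdry}, we get $\sum_j\|h_j(t)\|_m^2\ls\mathfrak R(t)$.

Now apply \eqref{hodge} to $X=\chi z^\pm$, once with $w\equiv1$ and once with $w=w^\mp$. We have
\[
\Div X=\nabla\chi\cdot z^\pm,\qquad N\cdot\Delta_\la\un X=\chi\zeta_\la^\pm+N\cdot[\Delta_\la,\chi]Z^\pm.
\]
Since $w_\la\le\la^{1/2}$, the divergence and the commutator contribute at most
\[
C\big(1+\|\bar z^\pm\|_{m-3/4}+\|Z^\pm\|_{m-3/4}\big)\le\delta\cN_m+C_\delta,
\]
by \eqref{half}, \eqref{int} and \eqref{Z}. Summing over $j$ and using Propositions \ref{curl} and \ref{bdry}, we arrive at
\begin{equation}\label{final}
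\cN_m(t)^2+\int_0^t\cF_m^2\,d\tau\ls\cN_m(0)^2+\int_0^t\cN_m(\cN_m+\cF_m)\,d\tau .
\end{equation}
By the inequalities of Young and Gronwall, the left side is $\ls\cN_m(0)^2$.
\end{proof}

\subsection{The two-dimensional case}\label{2d}

In case (c) the surface consists of magnetic field lines, and the pressure gains half a derivative.

\begin{proof}[Proof of Theorem \ref{apriori} in case \textup{(c)}]
We make the a priori assumption
\begin{equation}\label{boot2}
\int_0^T\|D^\mp f^\pm_{j,\la}\|_{L^2(\cO_j)}\,dt\le\la^{-s_0}\qquad\text{for all $j$ and all }\la\ge\la_0,
\end{equation}
where again $f_{j,\la}^\pm=I_\la(\chi_jz^\pm)$. Since the solution is smooth, we can run the proof of Proposition \ref{ghost} directly with $\nu=\infty$. Then \eqref{slab} gives $\int M_\la\ls\la^{3-2s_0}=\la^{-4\ep}$, as before. For $\nu=\infty$, the last bound in \eqref{fl} served only to truncate the weights. Hence Proposition \ref{ghost} holds with $w^\pm_\la(x)=\fint_{B_{1/\la}(x)}W^\pm$. We define $\cF_m$ with these weights, and \eqref{bil} remains valid.

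In dimension two, \eqref{bh} and \eqref{half} give $\|\chi h\|_{m+1/2}\ls\cN_m$. By Lemma \ref{patch}, \eqref{P0} and \eqref{bil},
\[
\sum_j\|h_j\|_{m+1/2}\ls\cN_m,\qquad\|\bar P\|_{m+1}\ls\cN_m+\cF_m .
\]
The first bound and \eqref{int} imply $\cN_m\ls1+\sum_\pm\|\bar z^\pm\|_m$. The second bound and \eqref{loc} imply
\begin{equation}\label{Df}
\seq{1_{\cO_j}D^\mp f^\pm_{j,\la}}_m\ls\cN_m+\cF_m .
\end{equation}
So the proof of Proposition \ref{curl} applies to $f^\pm_{j,\la}$ itself, and it yields \eqref{final}.

Taking $m=s_0$ in \eqref{final} and \eqref{Df}, we see that the left side of \eqref{boot2} is $O(T^{1/2}\la^{-s_0})$. If $T_1$ is small, a continuity argument removes the assumption \eqref{boot2}.
\end{proof}

\begin{remark}\label{casec}
In case (c), the properties (i), (iii) and \eqref{grad} of Proposition \ref{ghost} are thus available for smooth solutions. So is Proposition \ref{DtP}: the first paragraph of its proof is then unnecessary, and the rest is unchanged.
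\end{remark}

\section{Local well-posedness}

\subsection{Difference estimates}

For two states in $\cU$ put $\Omega_\cap=\Omega\cap\tilde\Omega$, $y^\pm=z^\pm-\tilde z^\pm$ and $\pi=P-\tilde P$. For a positive function $\alpha$ define
\[
\cD_\alpha=\frac12\sum_\pm\int_{\Omega_\cap}\alpha|y^\pm|^2+2\int_{\Omega\setminus\tilde\Omega}\alpha P+2\int_{\tilde\Omega\setminus\Omega}\alpha\tilde P,\qquad\cD=\cD_1 .
\]
The domain $\Omega_\cap$ is uniformly Lipschitz, since it is locally the region above $\max(h,\tilde h)$. The functional $\cD$ is nonnegative, and it vanishes only if the two states coincide.

\begin{proposition}\label{diff}
Let two solutions stay in $\cU$ on $[0,T]$, $T\le T_1$. In case \textup{(c)} assume that they are smooth. Then $\cD(t)\ls\cD(0)$ on $[0,T]$.
\end{proposition}

\begin{proof}
Each solution has its own weights. Put $V^\pm=W^\pm+\tilde W^\pm$, $V=V^++V^-$, $\alpha=e^{-L(\Theta+\tilde\Theta)}$, $\mathbf y=(y^+,y^-)$, $Y=y^++y^-$, and
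\[
\cG=\sum_\pm\int_{\Omega_\cap}V^\mp|y^\pm|^2+\int_{\Omega\setminus\tilde\Omega}VP+\int_{\tilde\Omega\setminus\Omega}V\tilde P .
\]
In $\Omega_\cap$ we have
\[
D^\mp y^\pm+y^\mp\cdot\nabla\tilde z^\pm+\nabla\pi=0,\qquad\Delta\pi=-\Div(y^-\cdot\nabla\tilde z^++y^+\cdot\nabla z^-).
\]
The boundary of $\Omega_\cap$ moves with speed $z^\pm\cdot n$ on $\Gamma$ and $\tilde z^\pm\cdot n$ on $\tilde\Gamma$. The integrands in $\cD_\alpha$ are continuous and lie in $W^{1,1}$ in space-time, so the transport formula applies. Since $P=0$ on $\Gamma$, it gives for instance
\[
\frac d{dt}\int_{\Omega\setminus\tilde\Omega}\alpha P=\int_{\Omega\setminus\tilde\Omega}D_t(\alpha P)+\frac12\int_{\pa\Omega_\cap}\alpha P\,Y\cdot n .
\]
Altogether $\frac d{dt}\cD_\alpha=\mathcal I_1+\mathcal I_2+\mathcal I_3+\mathcal I_4$, where
\begin{align*}
\mathcal I_1&=\frac12\sum_\pm\int_{\Omega_\cap}(D^\mp\alpha)|y^\pm|^2+2\int_{\Omega\setminus\tilde\Omega}D_t(\alpha P)+2\int_{\tilde\Omega\setminus\Omega}\tilde D_t(\alpha\tilde P),\\
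\mathcal I_2&=-\sum_\pm\int_{\Omega_\cap}\alpha\,y^\pm\cdot(y^\mp\cdot\nabla\tilde z^\pm),\qquad|\mathcal I_3|\le\sum_\pm\int_{\pa\Omega_\cap}\alpha|y^\pm|^2|y^\mp|,\\
\mathcal I_4&=\int_{\pa\Omega_\cap}\alpha\pi\,Y\cdot n-\int_{\Omega_\cap}\alpha\nabla\pi\cdot Y .
\end{align*}

\emph{Step 1: the term $\mathcal I_1$.} By \eqref{Theta} and \eqref{trans}, both $D_t(\Theta+\tilde\Theta)$ and $\tilde D_t(\Theta+\tilde\Theta)$ are at least $b_*V/4-C$. In $\Omega_\cap$ we have
\[
D^\mp(\Theta+\tilde\Theta)\ge b_*V^\mp-C-2V|y^\mp|.
\]
By Proposition \ref{DtP}, we can fix $L$ so large that
\begin{align*}
\mathcal I_1&\le-c\,\cG+C\cD+C\sum_\pm\int_{\Omega_\cap}(V^++V^-)|y^\mp||y^\pm|^2\\
&\le-c\,\cG+C\cD+C\cG^{1/2}\Big(\int_{\Omega_\cap}V|\mathbf y|^4\Big)^{1/2}.
\end{align*}
We now use Proposition \ref{ghost}(i) and interpolate with the $H^{s_0}$ bound of $\mathbf y$. Since $2s_0>d+1$,
\[
\int_{\Omega_\cap}V|\mathbf y|^4\ls\|\mathbf y\|_{L^\infty}^2\|\mathbf y\|_{L^2}\|\mathbf y\|_{H^1}\ls\|\mathbf y\|_{L^2}^{4-(d+1)/s_0}\ls\cD .
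\]

\emph{Step 2: the terms $\mathcal I_2$ and $\mathcal I_3$.} By \eqref{grad} and the trace theorem in $W^{1,1}(\Omega_\cap)$,
\[
|\mathcal I_2|+|\mathcal I_3|\ls\int_{\Omega_\cap}\Big(|\mathbf y|^3+\sum_\pm(V^\pm)^{1/2}|y^\mp||\mathbf y|\Big)\ls\cD+\cG^{1/2}\cD^{1/2}.
\]

\emph{Step 3: the boundary values of $\pi$.} In a boundary frame let $\eta=|h-\tilde h|$. On $\pa\Omega_\cap$ we have $|\pi|\ls\eta$. Let $V_\cap(x')$ be the value of $V$ on $\pa\Omega_\cap$. Since the Lipschitz constant of $\eta$ is at most $\frac12$, Fubini's theorem gives
\[
\int_{|x'|<r}V_\cap\,\eta^2\,dx'\ls\int_{|x'|<5r}\eta(x')^2\fint_{|y'-x'|<\eta(x')}V_\cap\,dy'\,dx'.
\]
By the surface estimate in Proposition \ref{ghost}(i), the last mean is $\ls V(x',x_d)$ for every $x_d$ between $h$ and $\tilde h$. The integral of the relevant pressure over this segment is $\gtrsim\eta^2$. Hence
\begin{equation}\label{pib}
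\int_{\pa\Omega_\cap}V\pi^2\ls\cG .
\end{equation}

\emph{Step 4: the term $\mathcal I_4$.} Write $\pi=\pi_0+\pi_1$, with $\pi_0\in H^1_0(\Omega_\cap)$ and $\pi_1$ harmonic. The equation for $\pi$ and \eqref{grad} give $\|\nabla\pi_0\|_{L^2}^2\ls\cG$. Let $\hat\alpha$ be the Whitney extension of $\alpha|_{\pa\Omega_\cap}$. Since $\Div Y=0$,
\[
\mathcal I_4=\int_{\Omega_\cap}\big(-\alpha\nabla\pi_0+(\hat\alpha-\alpha)\nabla\pi_1+\pi_1\nabla\hat\alpha\big)\cdot Y .
\]
Let $\delta=\dist(x,\pa\Omega_\cap)$, and let $x_*\in\pa\Omega_\cap$ satisfy $|x-x_*|\le2\delta$. By Proposition \ref{ghost}(iii), the oscillation of $\alpha$ on $B_{C\delta}(x)$ is $\ls\min(\delta^\ep,\delta V(x_*))$. So
\[
|\hat\alpha-\alpha|^2+\delta^2|\nabla\hat\alpha|^2\ls\delta^{1+\ep}V(x_*)\quad\text{at }x .
\]
By the maximum principle, the harmonic measure of $\Omega_\cap$ is dominated on $\Gamma$ by that of $\Omega$, and on $\tilde\Gamma$ by that of $\tilde\Omega$. The Poisson kernels of these two domains obey \eqref{green}. Therefore
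\[
|\pi_1(x)|+\delta|\nabla\pi_1(x)|\ls\mathcal M\pi(x_*),
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator of $\pa\Omega_\cap$. We combine the last two estimates, average over $x_*$, and integrate in $x$. Since $|x-x_*|^{\ep-d}$ is integrable,
\[
\big\|(\hat\alpha-\alpha)\nabla\pi_1+\pi_1\nabla\hat\alpha\big\|_{L^2}^2\ls\int_{\pa\Omega_\cap}V(\mathcal M\pi)^2\ls\int_{\pa\Omega_\cap}(\mathcal MV)\pi^2\ls\cG .
\]
Here we used the Fefferman--Stein inequality, the bound $\mathcal MV\ls V$ from Proposition \ref{ghost}(i), and \eqref{pib}. Thus $|\mathcal I_4|\ls\cG^{1/2}\cD^{1/2}$.

Collecting the estimates, we obtain $\frac d{dt}\cD_\alpha\le-c\,\cG+C\cD+C\cG^{1/2}\cD^{1/2}\le C\cD_\alpha$. Gronwall's inequality completes the proof.
\end{proof}

\subsection{Existence, uniqueness and continuous dependence}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal V=\{\bU:\dist_s(\bU,\bU_0)<\delta_1/2\}$.

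\emph{Step 1: a uniform time of existence.} A $C^\infty$ state in $\mathcal V$ generates a smooth solution, by Theorem \ref{smooth} with exponent $k$. As long as this solution stays in $\cU$ and $t\le T_1$, Theorem \ref{apriori} gives $\cN_s\ls1$. By \eqref{bc} and \eqref{loc},
\[
\|h_j(t)-h_j(t')\|_{L^2}+\|(1_{\cO_j}f^\pm_{j,\la})(t)-(1_{\cO_j}f^\pm_{j,\la})(t')\|_{L^2}\le C_\la|t-t'|^{1/2}
\]
for each $\la$. Since $s>s_0$, the high frequencies are uniformly small in $H^{s_0}$. Hence these solutions have a common modulus of continuity in time for $\dist_{s_0}$. So there is $T_0\in(0,T_1]$, independent of the initial state, before which none of them can reach the distance $3\delta_1/4$ from $\bU_0$.

Theorem \ref{apriori} with $m=k+1$ bounds the $H^{k+1}$ norm of the solution, and hence the norms in \eqref{wave} with exponent $k$. The condition \eqref{taylor} holds uniformly in $\cU$, and by compactness the surfaces lie in finitely many collars. Theorem \ref{smooth} therefore continues the solution up to $T_0$.

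\emph{Step 2: existence.} Let $\bU\in\mathcal V$. By Lemma \ref{dense} there are $C^\infty$ states $\bU^n\to\bU$ in $\cX^s$. A convergent sequence has uniformly small frequency tails. So there is an admissible $m$ with $m_\la/\la^s\to\infty$ and $\sup_n\cN_m(\bU^n)<\infty$. By Theorem \ref{apriori}, $\cN_m$ remains bounded on $[0,T_0]$, uniformly in $n$.

The functions $\bar z^{\pm,n}$ and $h_j^n$ have fixed compact supports and are equicontinuous in time. They therefore form a precompact set in $C([0,T_0];H^s)$. The pressure depends continuously on the state, so every limit point is a solution with initial state $\bU$, and it satisfies $\cN_s\ls1$. Proposition \ref{diff}, applied to pairs of smooth solutions, shows that there is only one limit point and that it does not depend on the sequence $\bU^n$. We call it $\mathcal S(\bU)$.

\emph{Step 3: continuity.} Let $\bU^n\to\bU$ in $\mathcal V$. By Step 2 there are $C^\infty$ states $\tilde\bU^n$ within $1/n$ of $\bU^n$ such that $\mathcal S(\tilde\bU^n)$ is within $1/n$ of $\mathcal S(\bU^n)$. Then $\tilde\bU^n\to\bU$, so Step 2 gives $\mathcal S(\tilde\bU^n)\to\mathcal S(\bU)$. Hence $\mathcal S(\bU^n)\to\mathcal S(\bU)$ in $C([0,T_0];\cX^s)$.

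\emph{Step 4: uniqueness.} In cases (a) and (b), consider any solution with initial state $\bU$. Suppose that it agrees with $\mathcal S(\bU)$ at a time $t_0<T_0$. Then both solutions stay in the open set $\cU$ for a short time after $t_0$, and Proposition \ref{diff} shows that they agree there. By continuity in time, they agree on $[0,T_0]$.
\end{proof}

\end{document}
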